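\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\roman*)}}

\def\RR{\mathbb{R}}
\def\cC{\mathcal{C}} \def\cK{\mathcal{K}} \def\cM{\mathcal{M}}
\def\cN{\mathcal{N}} \def\cO{\mathcal{O}} \def\cP{\mathcal{P}}
\def\cR{\mathcal{R}} \def\cT{\mathcal{T}} \def\cU{\mathcal{U}}
\def\cW{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\conorm}{\mathfrak{m}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rate}{rate}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
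\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{obs}[teo]{Remark}

\title[Robust mixing versus trapping regions]{Robust mixing \emph{versus} trapping regions\\ for arbitrary $C^1$ diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, on any closed manifold, the diffeomorphisms which either admit a trapping region or are robustly topologically mixing form a $C^1$-open and dense set. In particular, a $C^1$-generic transitive diffeomorphism is robustly transitive. No partial hyperbolicity is assumed. The proof goes through a description, stable under $C^1$-perturbations, of the statistics of Lebesgue almost every orbit.
\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed connected manifold $M$ is \emph{transitive} if one of its forward orbits is dense. It is \emph{topologically mixing} if, for any non-empty open sets $U,V$, the iterate $f^n(U)$ meets $V$ for all large $n$. Such a property is \emph{robust} when it is shared by a whole $C^1$-neighborhood of $f$.

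Transitivity fails as soon as $f$ has a \emph{trapping region}, that is, an open set $U\neq\emptyset,M$ with $f(\overline U)\subset U$. By the works of Bonatti and Crovisier \cite{BC} and of Abdenur and Crovisier \cite{AC}, generic diffeomorphisms know no other obstruction:
\medskip

\noindent{\bf Generic dichotomy.} \emph{A $C^1$-generic diffeomorphism without trapping region is topologically mixing.}
\medskip

The two alternatives are not on the same footing. A trapping region persists under perturbation, whereas a residual set of transitive maps might have a dense complement and contain no smooth map. Bonatti and Crovisier asked whether generic isolated chain-recurrence classes are robustly transitive \cite[Probl\`eme 1.3]{BC}. For proper classes the answer is negative \cite{BCGP}. For the whole manifold, Crovisier and Potrie \cite{CP} recently gave a positive answer among partially hyperbolic diffeomorphisms with a one-dimensional center bundle. We settle the general case.

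\begin{teoA}
For every closed connected manifold $M$, there is an open and dense subset $\cO\subset\Diff^1(M)$ such that each $f\in\cO$ either has a trapping region or is robustly topologically mixing.
\end{teoA}

Let $\cU_*$ be the interior, in $\Diff^1(M)$, of the set of diffeomorphisms without trapping region. Theorem A follows from a more precise statement.

\begin{teoB}
Each $f$ in an open and dense subset of $\cU_*$ has a hyperbolic periodic point $p$ such that $W^s(p_g)$ and $W^u(p_g)$ are dense in $M$ for every $g$ that is $C^1$-close to $f$.
\end{teoB}

These results are topological, but their proof is ergodic. On the way we describe the orbit of Lebesgue almost every point.

\begin{teoC}
The following holds for $f$ in a dense $G_\delta$ subset of $\cU_*$.
\begin{itemize}
\item For Lebesgue almost every $x$ and any limit $\mu$ of the measures $\frac1n\sum_{t<n}\delta_{f^t(x)}$, almost every ergodic component of $\mu$ has full support, and has a single Lyapunov exponent in each bundle of the finest dominated splitting of $f$. In particular, almost every forward orbit is dense.
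\item If $f$ has a strong unstable foliation, the orbit of each leaf is dense.
\end{itemize}
\end{teoC}

Theorem A also answers the second question raised in \cite{AC}.

\begin{corD}
A $C^1$-generic transitive diffeomorphism is robustly topologically mixing. The topologically mixing diffeomorphisms contain an open and dense subset of the robustly transitive ones.
\end{corD}

\begin{obs}
In its setting, \cite{CP} proves more: away from Anosov diffeomorphisms both strong foliations are robustly minimal, and there is a volume-preserving version. We do not extend these two statements. The results of \cite{CP} are not used below.
\end{obs}

\subsection{Techniques and some questions}

The approach of \cite{CP} rests on the geometry of the strong foliations and on \cite{ACW}. A map in $\cU_*$ need not have any uniformly hyperbolic bundle \cite{BV}. Generically one only has a dominated splitting $TM=F\oplus E$ such that the volume along $F$ is expanded \cite{BDP}. The iterates of an open set may then remain arbitrarily thin, and for $C^1$ maps nothing controls their shape. We overcome this in three steps.

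First, the iterates of a disc tangent to $F$ have a large volume, so they consist of many sheets. We regroup pieces of different sheets into as few Lipschitz graphs as possible. Each graph has bounded volume. Hence a partial entropy, which measures how many graphs are needed, is at least the volume growth. This refines the entropy inequalities of \cite{CCE,CYZ}, and it is stable under perturbations.

Second, for a dense set of $C^\infty$ maps the reverse inequality holds for \emph{all} ergodic measures, with equality only for SRB measures. We use random perturbations at all scales, as in \cite{KH}, and an idea of Tsujii \cite{T}: a coincidence between many independent branches has a large codimension. The SRB property comes from Yomdin's theory, as in Burguet's work \cite{Bu}. So the SRB measures of one smooth map govern the statistics of all the nearby $C^1$ maps.

Third, SRB measures equidistribute in any sufficiently fine oscillating pattern. This allows us to carry two conservative techniques over to the dissipative setting: the mixing of Oseledets directions of Ma\~n\'e and Bochi--Viana \cite{BoV}, and the removal of zero exponents by Jensen's inequality \cite{BB}. We obtain hyperbolic measures with a dominated splitting, hence periodic points, to which the connecting lemma applies.

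The second step holds in the $C^\infty$ topology, but the third one does not.

\begin{quest}
Does Theorem A hold in the $C^r$ topology, $r>1$, among the diffeomorphisms with a dominated splitting $F\oplus E$ that expand the volume along $F$ and contract it along $E$?
\end{quest}

We also leave open the question, asked in \cite{BCGP}, whether generic proper attractors are robustly transitive.

\subsection*{Organization of the paper}
Known results are collected in \S\ref{s.prelim}. In \S\ref{s.visible} we introduce visible measures and state three technical theorems. The main results are deduced from them in \S\ref{s.main}. Theorem \ref{t.srb} is proved in \S\ref{s.srb}, and Theorems \ref{t.conformal} and \ref{t.nonzero} are proved in \S\ref{s.towers}.

\section{Preliminaries}\label{s.prelim}

We put $d=\dim M$ and denote by $\Leb$ the normalized volume. Measures are probabilities, with the weak-$*$ topology. We write
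\[
\delta^g_n(x)=\frac1n\sum_{t=0}^{n-1}\delta_{g^t(x)},\qquad S^g_n\varphi=\sum_{t=0}^{n-1}\varphi\circ g^t .
\]
Singular values are denoted by $\sigma_1\geq\dots\geq\sigma_d$ and the conorm by $\conorm$. The integrated Lyapunov exponents of a measure are $\lambda_1\geq\dots\geq\lambda_d$. All our arguments are local in $\Diff^1(M)$, and $H\geq 3$ is a bound for $\|Dg^{\pm1}\|$. In a dominated splitting, the most expanded bundle is written first.

\subsection{Cones and aligned points}\label{ss.cones}

Let $\Omega\subset M$ be compact, and let $\cC=\{\|v^E\|\leq\|v^F\|\}$ be a continuous cone field, defined near $\Omega$, which is strictly invariant under $Df$ at the points of $\Omega\cap f^{-1}(\Omega)$. The maximal invariant set of $\Omega$ then has a dominated splitting $F\oplus E$. We denote by $\psi$ a continuous extension to $M$ of $\log|\det Df|_F|$. The pair $(\Omega,\cC)$ is \emph{volume expanding} if $\int\psi\,d\mu>0$ for every invariant measure $\mu$ on $\Omega$. A dominated splitting with this property gives such a pair, on a small neighborhood of the set that carries it.

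Fix a small $\eps>0$. Two points of $\Omega$ are \emph{aligned} if they are equal, or if they are $\eps$-close and the geodesic segment between them is tangent to $\cC$ at its midpoint. For $g$ in a $C^1$-neighborhood of $f$ we have:
\begin{itemize}
\item[(A1)] If $x,y$ are aligned and $g(x),g(y)$ are $\eps$-close points of $\Omega$, then $g(x),g(y)$ are aligned.
\item[(A2)] A set of pairwise aligned points lies in a Lipschitz graph. Its $\dim F$-dimensional volume is therefore uniformly bounded.
\end{itemize}
A \emph{$\cC$-disc} is a $C^1$ disc of dimension $\dim F$ whose points are pairwise aligned.

\subsection{$C^1$-generic dynamics}

A generic $f\in\cU_*$ has the following properties. The \emph{index} of a hyperbolic set is its unstable dimension.
\begin{itemize}
\item[(G1)] \cite{BC} Periodic orbits exist, are hyperbolic, and have dense stable and unstable manifolds. If the index of $O$ is at least that of $O'$, then $W^u(O)$ and $W^s(O')$ have a transverse intersection.
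\item[(G2)] \cite{AC} For any periodic point $p$ and any $j$, the manifolds $W^u(f^j(p))$ and $W^s(p)$ have a transverse intersection.
\item[(G3)] \cite{BDP}, see also \cite[Chapters 7 and 10]{BDV}. The finest dominated splitting of $TM$ is non-trivial. The volume is uniformly expanded along its first bundle and uniformly contracted along its last one.
\item[(G4)] \cite{M,ABC} Every ergodic measure is a limit of periodic measures, with convergence of the Lyapunov exponents.
\item[(G5)] \cite{BD}, \cite[\S\S3--5]{BBD} Suppose that there are periodic orbits of index $<i$ and of index $\geq i$. Then there are a hyperbolic basic set $K$ of index $i$ (a blender), a periodic orbit $O$ of index $i-1$ and a disc $\Delta\subset W^u(O)$ such that, for $g$ close to $f$, every disc $C^1$-close to $\Delta$ meets $W^s(K_g)$.
\end{itemize}

By (G3), it is enough to prove our theorems inside a small open set $\cU\subset\cU_*$ for which there are $\psi_0>0$ and a pair $(M,\cC)$ that is volume expanding, with rate larger than $\psi_0$, for all the maps of $\cU$. We fix such a set $\cU$.

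\subsection{Ergodic theory}

Let $f$ be a $C^\infty$ diffeomorphism.
\begin{itemize}
\item[(E1)] \cite{LY} An ergodic measure is \emph{SRB} if its entropy is the sum $\lambda^+$ of its positive exponents. Its conditional measures on unstable manifolds, and on fast unstable manifolds, then have positive densities, given by the usual infinite product of Jacobian ratios.
\item[(E2)] Let $\mu$ be invariant, $\beta>0$, and let $\cP$ be a finite partition with $\mu$-null boundary. There is a neighborhood $\cW$ of $\mu$ such that, for $g$ $C^0$-close to $f$ and $n$ large, the points with $\delta^g_n(x)\in\cW$ have at most $e^{(h(\mu)+\beta)n}$ different $\cP$-itineraries of length $n$. (This is the usual count of words with prescribed frequencies of subwords.)
\item[(E3)] \cite{Y}, see also \cite{Bu}. Given $\beta>0$, if $\cP$ is fine enough and $n$ is large, then $\int_P\|\wedge^kDf^n\|\,d\Leb\leq e^{\beta n}$ for every $k$ and every $P\in\bigvee_{t<n}f^{-t}\cP$. (Apply Yomdin's bound on local volume growth to the coordinate $k$-planes, and integrate.)
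\item[(E4)] \cite{DW} If $\nu$ is ergodic with positive entropy, there is $\gamma>0$ such that, for almost every $x$ and all small $\rho$, one has $d(f^t(x),x)>\rho$ whenever $0<|t|\leq\rho^{-\gamma}$.
\end{itemize}
The next fact and the next lemma only require $f$ to be $C^1$.
\begin{itemize}
\item[(E5)] \cite[Proposition 1.4]{C1}, \cite[\S8]{ABC} If an ergodic measure is hyperbolic and its unstable/stable splitting is dominated, then almost every point is a limit of periodic points of the same index whose local stable manifolds have a uniform size.
\end{itemize}

\begin{lema}\label{l.pliss}
Let $\chi$ be continuous, $c,\kappa>0$, and let $\cK$ be a compact set of $f$-invariant measures, almost all of whose ergodic components satisfy $\int\chi>3c$. There is $N$ with the following property. If $g$ is $C^0$-close to $f$ and $\mu$ is a $g$-invariant measure close to $\cK$, then outside a set of measure $\kappa$,
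\[
S^g_t\chi(x)\geq ct\quad\text{and}\quad S^g_t\chi(g^{-t}(x))\geq ct\qquad\text{for all }t\geq N .
\]
The same holds, outside a proportion $\kappa$ of the times, for the sums contained in a long orbit segment whose empirical measure is close to $\cK$.
\end{lema}

\begin{proof}
By compactness we may assume that $\cK$ is a single measure. For $L$ large, the closed set $\{S^f_L\chi\leq 2cL\}$ has measure less than a prescribed $\kappa'$, and this persists for nearby measures. By the maximal inequality, outside a proportion $O(\sqrt{\kappa'})$ of the times, each interval starting or ending at the given time visits this set with frequency at most $\sqrt{\kappa'}$. The sum of $\chi$ over such an interval of length $t$ is at least $\frac32ct-O(L)$.
\end{proof}

\section{Visible measures}\label{s.visible}

\subsection{Definition and first properties}

For a diffeomorphism $g$ and an open set $\cW$ of measures, let
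\[
\rate(g,\cW)=\limsup_{n\to\infty}\tfrac1n\log\Leb\{x:\ \delta^g_n(x)\in\cW\}\leq0 .
\]

\begin{defi}
A measure is \emph{visible} for $f$ if $\rate(f,\cW)=0$ for each of its neighborhoods $\cW$. We denote by $\cN_0(f)$ the larger set of measures whose neighborhoods satisfy $\limsup_{g\to f}\rate(g,\cW)=0$, where $g\to f$ in the $C^1$ topology and $g=f$ is allowed. Its closed convex hull is $\cN(f)$.
\end{defi}

These are compact sets of $f$-invariant measures, and they are upper semi-continuous in $f$. By the Borel--Cantelli lemma, for Lebesgue almost every $x$ all the limits of $\delta^f_n(x)$ are visible.

\subsection{Typical smooth diffeomorphisms}

Let $(\Omega,\cC)$ be volume expanding for $f$, and put $\Omega^g_n=\bigcap_{t=0}^ng^{-t}(\Omega)$. We say that $g$ is \emph{$\eta$-close} to $f$ if it satisfies (A1), if $d_{C^0}(f,g)<\eta$, and if for all large $n$
\begin{equation}\label{e.jac}
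\log|\det Dg^n|_P|\geq S^g_n\psi(x)-\eta n
\end{equation}
for every $x\in\Omega^g_n$ and every plane $P\subset\cC(x)$ of dimension $\dim F$. This holds if $g$ is $C^1$-close enough to $f$, but we will need the weaker notion.

\begin{teo}\label{t.srb}
There is a $C^\infty$-dense set $\cT\subset\Diff^\infty(M)$ with the following property. Let $f\in\cT$, let $(\Omega,\cC)$ be volume expanding, and let $\mu$ be an invariant measure on $\Omega$. Then one of the following holds.
\begin{enumerate}
\item Almost every ergodic component of $\mu$ is a visible SRB measure.
\item There are $\eta>0$ and a neighborhood $\cW$ of $\mu$ such that, for any $g$ that is $\eta$-close to $f$, all large $n$ and every $\cC$-disc $D$,
\[
\vol_D\{x\in D\cap\Omega^g_n:\ \delta^g_n(x)\in\cW\}\leq e^{-\eta n}.
\]
\end{enumerate}
\end{teo}

\begin{cor}\label{c.srb}
Let $f\in\cT\cap\cU$.
\begin{enumerate}[label={\upshape(\alph*)}]
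\item Almost every ergodic component of a measure in $\cN(f)$ is a visible SRB measure.
\item Let $g_k$ be $\eta_k$-close to $f$ for $(\Omega,\cC)$, with $\eta_k\to0$, and let $\mu_k\to\mu$ be ergodic measures of $g_k$. Assume either that $\Omega=M$ and $\mu_k$ is visible, or that $g_k$ is smooth and $\mu_k$ is an SRB measure, supported in the interior of $\Omega$, whose first $\dim F$ exponents are positive. Then $\mu\in\cN(f)$.
\end{enumerate}
\end{cor}

\begin{proof}
When $\Omega=M$, the volume is locally an integral of volumes on $\cC$-discs. So (ii) fails for the measures of $\cN_0(f)$, and (a) follows by taking barycenters. For the same reason (ii) fails for $\mu$ in the first case of (b). In the second case there is a $\cC$-disc almost all of whose points are generic for $\mu_k$, by (E1), and (ii) fails again.
\end{proof}

Let $\cR$ be the set of $f\in\cU$ such that almost every ergodic component of each measure of $\cN(f)$ belongs to $\cN(f)$. It contains $\cT\cap\cU$.

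\begin{lema}
The set $\cR$ is residual in $\cU$.
\end{lema}

\begin{proof}
Take $\varphi$ in a countable dense subset of $C^0(M)$, with Birkhoff limit $\bar\varphi$, and take $b$ rational. The function
\[
g\longmapsto\max_{\mu\in\cN(g)}\int(\bar\varphi-b)^+d\mu=\max_{\mu\in\cN(g)}\inf_n\int\big(\tfrac1nS^g_n\varphi-b\big)^+d\mu
\]
is upper semi-continuous, hence continuous at a generic $f$. If $b>\max_{\cN(f)}\int\varphi$, it vanishes at the maps of $\cT$ close to $f$, and therefore at $f$. So almost every ergodic component $\nu$ of a measure of $\cN(f)$ satisfies $\int\varphi\,d\nu\leq\max_{\cN(f)}\int\varphi$ for all $\varphi$. By the Hahn--Banach theorem, $\nu\in\cN(f)$.
\end{proof}

\subsection{Two generic properties}

From now on $V$ ranges over the closures of finite unions of elements of a countable basis of $M$. Let $\cN_V(f)$ be the set of measures of $\cN(f)$ supported in $V$. We say that $V$ is \emph{homogeneous} for $f$ if $\cN_V(f)\neq\emptyset$ and the maximal invariant set of $V$ has a dominated splitting
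\[
F_1\oplus\dots\oplus F_l
\]
which is the finest one on the support of every ergodic measure of $\cN_V(f)$. The splitting persists for $g$ close to $f$, and we put $\psi^g_j=\log|\det Dg|_{F_j}|$. By domination, $F_1$ is volume expanding.

\begin{teo}\label{t.conformal}
For generic $f\in\cU$ and any homogeneous $V$, each ergodic measure of $\cN_V(f)$ has a single Lyapunov exponent in each bundle $F_j$.
\end{teo}

To deal with zero exponents we need slightly more general subsets of $\cN(f)$. A \emph{constraint} on an open set $\cU'\subset\cU$ is a family of Borel sets $Y_g\supset M\setminus V$, $g\in\cU'$, such that:
\begin{itemize}
\item[($*$)] If $f\in\cR\cap\cU'$ and $\mu\in\cN(f)$ satisfy $\mu(Y_f)>0$, then $\mu'(Y_g)>0$ for every $g\in\cU'$ that is $C^0$-close to $f$ and every $g$-invariant $\mu'$ close to $\mu$.
\end{itemize}
We then put $\cM(g)=\{\mu\in\cN(g):\mu(Y_g)=0\}\subset\cN_V(g)$. On $\cR\cap\cU'$ these sets are compact, upper semi-continuous, and stable under ergodic decomposition. The constraint $Y_g=M\setminus V$ gives $\cM=\cN_V$.

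\begin{teo}\label{t.nonzero}
Fix a constraint on $\cU'$. For generic $f\in\cU'$, if $V$ is homogeneous and $\cM(f)\neq\emptyset$, then $\max_{\mu\in\cM(f)}\int\psi^f_j\,d\mu\neq0$ for every $j$.
\end{teo}

\section{Proof of the main results}\label{s.main}

\subsection{Constraints produce periodic points}

\begin{lema}\label{l.periodic}
Fix a constraint on $\cU'$. For generic $f\in\cU'$, if $V$ is homogeneous and $\cM(f)\neq\emptyset$, then there are a periodic point $q$ of $f$, maps $g_k\in\cT$ converging to $f$, and ergodic SRB measures $\mu_k\in\cM(g_k)$ such that:
\begin{itemize}
\item $q$ has the same index as some hyperbolic ergodic measure of $\cM(f)$;
\item for a set of points of positive $\mu_k$-measure, the unstable manifold meets $W^s(q_{g_k})$ transversally.
\end{itemize}
\end{lema}

\begin{proof}
Let $j$ be the largest integer such that $\max_{\cM(f)}\int\psi^f_j>0$, and let $\mu$ be an ergodic maximizer. By Theorem \ref{t.conformal}, its exponents on $F^j:=F_1\oplus\dots\oplus F_j$ are positive. We have $j<l$ by (G3), and $\int\psi^f_{j+1}\,d\mu<0$ by Theorem \ref{t.nonzero}. So $\mu$ is hyperbolic with unstable bundle $F^j$.

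A generic $f$ is a continuity point of $\cM$ on $\cR\cap\cU'$. Hence for any $g_k\to f$ in $\cT$ there are $\mu_k\in\cM(g_k)$ converging to $\mu$. Since $\mu$ is ergodic, they can be chosen ergodic, and they are SRB by Corollary \ref{c.srb}. Apply Lemma \ref{l.pliss} to a continuous extension of $\log\conorm(Df^N|_{F^j})$, with $N$ large. It gives sets $Z_k$ with $\mu_k(Z_k)\geq\frac12$ whose points have unstable discs of a uniform size, tangent to $F^j$. The accumulation set of the $Z_k$ has $\mu$-measure at least $\frac12$, so it contains a point $z$ as in (E5). Take for $q$ one of the corresponding periodic points, close enough to $z$, and pass to a subsequence.
\end{proof}

\subsection{Proof of Theorem C}

Let $f\in\cU$ be generic, and suppose that $V$ is homogeneous. Apply Lemma \ref{l.periodic} to $\cM=\cN_V$. The support of $\mu_k$ contains its unstable manifolds, so it contains $W^u(q_{g_k})$ by the inclination lemma. In the limit, $V$ contains the unstable manifold of the orbit of $q$. By (G1), $V=M$.

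Now choose an ergodic measure in $\cN(f)$ whose support carries a dominated splitting with the largest possible number of bundles. Every small neighborhood $V$ of this support is homogeneous, so the support is $M$. Hence the finest dominated splitting of $M$ is the finest one on the support of every ergodic measure of $\cN(f)$. Any $V$ with $\cN_V(f)\neq\emptyset$ is thus homogeneous, and equals $M$. This shows that all the measures of $\cN(f)$ have full support. Together with Theorem \ref{t.conformal}, it gives the first item.

For the second item, fix a ball $B$ and take $g\in\cT$ close to $f$. All the measures of $\cN(g)$ charge $B$. Apply Theorem \ref{t.srb} to $g$, with $F$ the strong unstable bundle. For almost every point of any strong unstable disc, the limits of the empirical measures lie in $\cN(g)$. So every such disc of radius $1$ has an iterate that meets $B$. By compactness this property is open in $g$, and we let $B$ run over a countable basis.\qed

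\subsection{Robust density of a stable manifold}

\begin{prop}\label{p.dense}
Each $f$ in an open and dense subset of $\cU$ has a hyperbolic periodic orbit whose stable manifold is robustly dense.
\end{prop}

\begin{proof}
Let $f_0$ be generic, with finest dominated splitting $F_1\oplus\dots\oplus F_l$. We look for such a map near $f_0$. Let $i$ be the largest integer such that $\int\psi^{f_0}_i\,d\mu>0$ for \emph{all} $\mu\in\cN(f_0)$. By (G3), $1\leq i<l$. Since $M$ is homogeneous, the ergodic measures of $\cN(f_0)$ have positive exponents on $F^i=F_1\oplus\dots\oplus F_i$. By compactness there are $N_0$ and $c>0$ such that
\[
\chi=\tfrac1{N_0}\log\conorm(Df_0^{N_0}|_{F^i})-c
\]
satisfies $\int\chi\,d\mu>3c$ for all $g$ close to $f_0$ and all $\mu\in\cN(g)$.

Fix a thin cone field around $F^i$. Along orbit segments of length $t$ that stay close to the orbit of $x$, its vectors are expanded at least by a constant times $e^{S^g_t\chi(x)}$. As usual \cite[\S2]{ABV}, this gives $r_0>0$ with the following property. If $U$ is a neighborhood of $x$ and $S^g_n\chi(x)$ is large enough in terms of $U$, then $g^n(U)$ contains a disc of dimension $\dim F^i$, tangent to the cone field, centered at $g^n(x)$, of radius
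\begin{equation}\label{e.radius}
r_0\min_{0\leq t\leq n}\exp S^g_t\chi(g^{n-t}(x)).
\end{equation}

Some ergodic measure of $\cN(f_0)$ has non-positive exponents on $F_{i+1}$. By (G4) and Franks' lemma, there is an open set $\cU'$, arbitrarily close to $f_0$, whose maps have a hyperbolic periodic point $p_g$ of index $\dim F^i$, along the orbit of which $\chi$ has positive mean. We take $\cU'$ so small that $p_g$ is the only point of its period in a fixed neighborhood. It then depends continuously on $g\in\cU'$ for the $C^0$ topology. Choose $r_1>0$ such that, for any $0<a\leq1$, a disc as above of radius $r_0a$ whose center is $r_1a$-close to $p_g$ meets $W^s(p_g)$. Put
\[
Y_g=\Big\{x:\ d(x,p_g)<r_1\inf_{t\geq0}\exp S^g_t\chi(g^{-t}(x))\Big\}.
\]

This is a constraint, with $V=M$. Indeed, suppose that $\mu(Y_f)=3\kappa>0$, and let $N$ be given by Lemma \ref{l.pliss}. Restricting the infimum to $t\leq N$ defines an open condition on $(g,x)$, which holds with $\mu'$-probability larger than $2\kappa$. Outside a set of measure $\kappa$ the two infima agree. This proves ($*$).

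We claim that $\cM(f)=\emptyset$ for generic $f\in\cU'$. If not, apply Lemma \ref{l.periodic}. The index of $q$ is at least $\dim F^i$. By (G1) and the inclination lemma, for $k$ large the unstable manifold of a $\mu_k$-typical point meets the stable manifold of the orbit of $p_{g_k}$ at some point $y$. Since $\int\chi\,d\mu_k>0$, the backward sums of $\chi$ are bounded below on a neighborhood of $y$ in this unstable manifold. Since $\chi$ has positive mean along the orbit of $p_{g_k}$, the sums of $\chi$ over all the segments of the forward orbit of $y$ are also bounded below. So some iterate of $y$ has a neighborhood in its unstable manifold that is contained in $Y_{g_k}$. By (E1) we get $\mu_k(Y_{g_k})>0$, a contradiction.

Fix such a generic $f$, a map $g$ close to $f$ and a non-empty open set $U$. Choose $x\in U$ whose empirical measures accumulate only on $\cN(g)$. Then $S^g_n\chi(x)\to+\infty$. Every measure of the compact set $\cN(f)$ charges $Y_f$, and the proof of ($*$) applies equally to long orbit segments. So there are arbitrarily large $n$ with
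\[
d(g^n(x),p_g)<r_1\min_{0\leq t\leq n}\exp S^g_t\chi(g^{n-t}(x)).
\]
By \eqref{e.radius}, $g^n(U)$ meets $W^s(p_g)$.
\end{proof}

\subsection{Proof of Theorems A and B and of Corollary D}

Let $f\in\cU_*$ be generic. Proposition \ref{p.dense}, applied to $f$ and to $f^{-1}$, gives periodic orbits $O^s$ and $O^u$ such that $W^s(O^s)$ and $W^u(O^u)$ are robustly dense.

For periodic orbits of $f$, write $O\prec O'$ if $W^s(O_g)\subset\overline{W^s(O'_g)}$ for all $g$ close to $f$. This relation is transitive. By (G1) and the inclination lemma, it holds when the index of $O$ is at least that of $O'$. It also holds when $O$ is as in (G5) and $O'\subset K$. Indeed, an open set that meets $W^s(O_g)$ has an iterate containing a disc close to $\Delta$, so it meets $W^s(K_g)\subset\overline{W^s(O'_g)}$. Raising the index one unit at a time, we get $O^s\prec O^u$.

Hence both invariant manifolds of $O^u$ are robustly dense. Let $p\in O^u$. By (G2) and the inclination lemma, the manifolds $W^s(g^j(p_g))$ all have the same closure, and so do the manifolds $W^u(g^j(p_g))$. This proves Theorem B.

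If $W^s(p_g)$ and $W^u(p_g)$ are dense, then $g$ is topologically mixing, again by the inclination lemma. The maps with a trapping region form an open set whose union with $\cU_*$ is dense. This proves Theorem A. A transitive map of $\cO$ has no trapping region, which gives Corollary D.\qed

\section{Visible measures are typically SRB}\label{s.srb}

This section proves Theorem \ref{t.srb}. The letter $C$ denotes constants that do not depend on the time $n$.

\subsection{A partial entropy}

Let $f$ be smooth, let $(\Omega,\cC)$ be volume expanding and let $\nu$ be an ergodic measure on $\Omega$. There are two cases.
\begin{itemize}
\item \emph{Forward type:} all the exponents along $F$ are positive. We put $\hat f=f$ and let $W(x)$ be the Pesin unstable manifold tangent to $F$.
\item \emph{Backward type:} some exponent along $F$ is non-positive, so that all the exponents along $E$ are negative. We put $\hat f=f^{-1}$ and let $W(x)$ be the Pesin stable manifold tangent to $E$.
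\end{itemize}
In both cases $\hat f$ expands $W$. Let $\cC^W$ be the closed cone field around $TW$, that is, $\cC$ or the closure of its complement. Let $B_n(x,r)$ denote the Bowen balls of $\hat f$.

Cover almost all of $M$ by countably many disjoint compact sets, called \emph{boxes}. Each box lies in a Pesin block and is much smaller than the local leaves $W_{loc}(x)$ of this block, so it is partitioned by these leaves. We have:
\begin{itemize}
\item[(A3)] Let $x,y$ be in the same box. If $\hat f^{-t}(x)$ and $\hat f^{-t}(y)$ are joined, for all $t\geq0$, by a segment of length at most $\eps$ with direction in $\cC^W$, then $y\in W_{loc}(x)$.
\end{itemize}
To see this, join $y$ to a point $y'\in W_{loc}(x)$ by a segment in the complementary cone. If $y\neq y'$, then by domination $d(\hat f^{-t}y,\hat f^{-t}y')$ becomes much larger than the two other sides of the triangle formed with $\hat f^{-t}x$, which is impossible.

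Let $\nu_x$ be the conditional measures of $\nu$ on the local leaves in the boxes, and put
\[
h^*(\nu)=\esssup_x\ \liminf_{n\to\infty}-\tfrac1n\log\nu_x\big(B_n(x,\eps/12)\big).
\]
Covering a set of large measure by Bowen balls shows that $h^*(\nu)\leq h(\nu)$.

\begin{prop}\label{p.typical}
There is a $C^\infty$-dense set $\cT$ such that, for $f\in\cT$ and for all $(\Omega,\cC)$ and $\nu$ as above, $h^*(\nu)\leq\int\psi\,d\nu$. If equality holds, then $\nu$ is a visible SRB measure.
\end{prop}

\subsection{Random perturbations}

Embed $M$ in $\RR^D$, with tubular projection $\pi$, and let $f_0$ be a smooth diffeomorphism. Put $\rho_n=e^{-\sqrt n}$ and $a_n=e^{-n^{3/4}}$. Let $Z_n\subset M$ be a maximal $\rho_n$-separated set. For $z\in Z_n$, let $\theta_{n,z}$ be a rescaled bump function, equal to $1$ on $B(z,2\rho_n)$ and supported in $B(z,3\rho_n)$. Consider
\[
f(x)=\pi\Big(f_0(x)+\sum_{n\geq n_0}\sum_{z\in Z_n}\theta_{n,z}(x)\,\omega_{n,z}\Big),
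\]
where the $\omega_{n,z}$ are independent and uniformly distributed in the ball of radius $a_n$ of $\RR^D$. Since $\sum a_n\rho_n^{-k}<\infty$ for every $k$, this is a smooth diffeomorphism, arbitrarily $C^\infty$-close to $f_0$ if $n_0$ is large. We will show that almost every $f$ satisfies Proposition \ref{p.typical}.

A \emph{datum} consists of a type (forward or backward, which determines $\hat f$), a set $\cW$ in a countable basis of the space of measures, integers $k,K\geq1$, and positive rationals $a,b,r_0,\beta$. There are countably many data. Given one, put $C_1=K(b+\log H)+1$ and fix an integer $J>(dC_1+1)/\beta$.

A \emph{configuration} of level $n$ consists of a point $x'$ in a fixed maximal $e^{-C_1n}$-separated subset of $M$, and of points $z_1,\dots,z_J\in Z_n$ such that the balls $B(z_j,3\rho_n)$ are disjoint. Let $Q$ be the union of these balls. An orbit segment $y,f(y),\dots,f^t(y)$ is \emph{free} if its points, except perhaps the last one, lie outside $Q$. Define:
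\begin{itemize}
\item $A$, the set of $y$ such that the segment from $y$ to $f^n(y)$ is free, $\delta^f_n(y)\in\cW$, and $\|\wedge^kDf^n(y)\|>e^{an}$;
\item $\Gamma$, the set of $y$ such that $d(\hat f^{-t}y,\hat f^{-t}x')\leq r_0e^{-bt}$ for $0\leq t\leq Kn$, and both of these orbit segments are free;
\item $\Theta$, the $r$-neighborhood of $\Gamma$, where $r=H^{-3n}$.
\end{itemize}
The set $\Theta$ will be a thin tube around a leaf of $W$. According to the type, put
\begin{align*}
X_j&=\Leb\{y\in\Theta\cap B(z_j,2\rho_n):\ f(y)\in A\}&&\text{(forward),}\\
X_j&=\Leb\{y\in A:\ f^n(y)\in B(z_j,2\rho_n),\ f^{n+1}(y)\in\Theta\}&&\text{(backward).}
\end{align*}

\begin{lema}\label{l.random}
Almost surely, for each datum and all large $n$, every configuration of level $n$ has an index $j$ such that $X_j\leq e^{\beta n}\Leb(A)\Leb(\Theta)$.
\end{lema}

\begin{proof}
Fix a configuration and condition on all the parameters except $\omega_{n,z_1},\dots,\omega_{n,z_J}$. This determines $f$ outside $Q$, and hence $A$ and $\Theta$. The variable $X_j$ depends only on $\omega_{n,z_j}$, so the $X_j$ are independent. For $y\in B(z_j,2\rho_n)$, the law of $f(y)$ has a density bounded by $Ca_n^{-d}$. By Fubini's theorem, the expectation of $X_j$ is at most $Ca_n^{-d}\Leb(A)\Leb(\Theta)$. So the inequality fails for all $j$ with probability at most $(Ca_n^{-d}e^{-\beta n})^J$. There are at most $Ce^{dC_1n}\rho_n^{-dJ}$ configurations, and the product of these two numbers is at most $e^{-n+o(n)}$. The Borel--Cantelli lemma concludes.
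\end{proof}

\begin{proof}[Proof of Proposition \ref{p.typical}]
Let $f$ satisfy Lemma \ref{l.random}, put $\bar\psi=\int\psi\,d\nu>0$, and assume $h^*(\nu)\geq\bar\psi$. Fix $0<h<h^*(\nu)$, a small $\beta$ and a neighborhood $\cW$ of $\nu$. Let $k$ be the number of positive exponents of $\nu$ and take $a\in(\lambda^+-\beta,\lambda^+)$. Take $b>0$ strictly between the exponents of $\hat f$ along $W$ and its other exponents.

By Egorov's theorem there are a point $x$ and a set $G\subset W_{loc}(x)$ of small diameter, with $x\in G$ and $\nu_x(G)>0$, such that uniformly for $y\in G$ and $n$ large:
\begin{enumerate}[label={\upshape(\arabic*)}]
\item $\nu_x(B_n(y,\eps/12))\leq e^{-hn}$;
\item $d(f^t(y),y)>5\rho_n$ for $0<|t|\leq n^2$, by (E4);
\item the Birkhoff and Oseledets limits hold, for the segments of length $n$ which start or end at $y$, and $y$ lies in a fixed Pesin block whose slowness is much smaller than $\beta$.
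\end{enumerate}
We take $r_0$ much smaller than the size of $W_{loc}(x)$, and $G$ much smaller than $r_0$. The integer $K$ is chosen below. Let $\bar\nu$ be the normalized restriction of $\nu_x$ to $G$. By (1), there is $\gamma>0$ such that any ball of radius $\rho$ has $\bar\nu$-measure $O(\rho^\gamma)$.
\smallskip

\noindent\emph{Choice of the configuration.} Assign to each $y\in G$ a nearest point $z(y)\in Z_n$. Draw $y_1,\dots,y_J$ independently with law $\bar\nu$, put $z_j=z(y_j)$, and let
\[
G_j=\{y\in G:\ z(y)=z_j,\ d(f^t(y),z_i)>4\rho_n\text{ for all }i\text{ and }0<|t|\leq n^2\}.
\]
With probability $1-O(n^2\rho_n^\gamma)$, the balls $B(z_j,3\rho_n)$ are disjoint, the points $f^t(x)$ with $|t|\leq n^2$ are $4\rho_n$-far from the $z_i$, and $y_j\in G_j$ for all $j$. For the last property we use (2) when $i=j$ and independence when $i\neq j$. Once the other points are fixed, $G_j$ takes at most $\#Z_n=O(\rho_n^{-d})$ values. So the event that $y_j\in G_j$ and $\bar\nu(G_j)<\rho_n^{d+1}$ has probability $O(\rho_n)$. We may therefore fix $z_1,\dots,z_J$ with all these properties and with $\bar\nu(G_j)\geq\rho_n^{d+1}$ for every $j$. We let $x'$ be a nearest point to $\bar x$, where $\bar x=x$ in the forward type and $\bar x=f(x)$ in the backward type.
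\smallskip

\noindent\emph{Volume of the tube.} If $y\in\Gamma$, then $d(\hat f^{-t}y,\hat f^{-t}\bar x)\leq2r_0e^{-bt}$ for $t\leq Kn$. Join $y$ to $y'\in W_{loc}(\bar x)$ by a segment in the cone complementary to $\cC^W$. Under $\hat f^{-t}$ its length is multiplied by at least $C^{-1}e^{-b't}$, for some $b'<b$, but it remains $O(e^{-bt})$. So $d(y,y')\leq Ce^{-(b-b')Kn}\leq r$ if $K$ is large. Writing $d'$ for the codimension of $W$, we get
\[
\Leb(\Theta)\leq Cr^{d'}.
\]

\noindent\emph{Lower bound for $X_j$.} For $y\in G_j$, let $\Delta$ be the disc of radius $e^{-\beta n}$ centered at $\hat f^n(y)$ in its leaf. By (3) it is well defined, and all its iterates under $\hat f^{-1}$ have diameter less than $e^{-\beta n/2}$, which is much smaller than $\rho_n$. We define a set $R(y)$ as follows.

In the forward type, $f^{-n}(\Delta)$ is contained in $\Gamma$, and $R(y)$ is its $r$-neighborhood. In the backward type, $f^{n+1}(\Delta)$ is contained in $\Gamma$. Through the points $w\in\Delta$ draw parallel flat $\cC$-discs $D_w$, and let $R(y)$ be the union of the preimages under $f^{n+1}$ of the discs of radius $r$ centered at $f^{n+1}(w)$ in $f^{n+1}(D_w)$. In both cases the Jacobian along the $\cC$-discs involved is $e^{\bar\psi n+o(n)}$, so
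\[
\Leb(R(y))\geq r^{d'}e^{-(\bar\psi+d\beta)n}.
\]
During these $n+1$ steps, the points of $R(y)$ follow the orbit of $y$ within $2e^{-\beta n/2}$. Their segments of length $n$ are thus free and have their empirical measure in $\cW$. Moreover the derivatives along the two orbits are exponentially close in the Lyapunov norms, so the unstable cones are preserved and $\|\wedge^kDf^n\|>e^{an}$. Hence $R(y)$ is contained in the set measured by $X_j$.

By (1), $G_j$ contains an $(n,\eps/12)$-separated set with $e^{hn-o(n)}$ points, and their sets $R(y)$ are disjoint. So $X_j\geq r^{d'}e^{(h-\bar\psi-d\beta)n-o(n)}$ for every $j$. Lemma \ref{l.random} now gives
\[
\Leb(A)\geq e^{(h-\bar\psi-(d+2)\beta)n}\qquad\text{for all large }n.
\]

Let $h\to h^*(\nu)$ and $\beta\to0$. Since $\Leb(A)\leq1$, we get $h^*(\nu)=\bar\psi$, and then $\rate(f,\cW)=0$. So $\nu$ is visible. For $\cW$ small, (E2) and (E3) give $e^{an}\Leb(A)\leq e^{(h(\nu)+2\beta)n}$. Thus $h(\nu)\geq\lambda^+$, and $\nu$ is SRB by Ruelle's inequality.
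\end{proof}

\subsection{Coherent sets}

A set $Z\subset\Omega^g_n$ is \emph{$n$-coherent} if $g^n$ sends any two aligned points of $Z$ to aligned points. The two orbits may separate in between. This is how pieces of different sheets get regrouped into one graph.

\begin{prop}\label{p.coherent}
Let $\nu$ be ergodic and $\beta>0$. There is a neighborhood $\cW$ of $\nu$ such that, if $g$ satisfies \textup{(A1)} and is $C^0$-close to $f$, and if $n$ is large (uniformly in $g$), then $\{x\in\Omega^g_n:\delta^g_n(x)\in\cW\}$ is a union of at most $e^{(h^*(\nu)+\beta)n}$ Borel $n$-coherent sets.
\end{prop}

\begin{proof}
Write $h=h^*(\nu)$. Fix a partition $\cP$ of diameter less than $\eps$, and $\kappa>0$ small compared with $\beta/\log\#\cP$.
\smallskip

\noindent\emph{Labels.} In each local leaf of a box, the points with $\nu_x(B_l(x,\eps/12))\geq e^{-(h+\beta/4)l}$ are covered by at most $e^{(h+\beta/4)l}$ balls $B_l(\cdot,\eps/4)$. The centers can be taken in a fixed finite set, so we can number these balls measurably. Almost every point satisfies this inequality for arbitrarily large $l$. Using finitely many boxes and finitely many large values of $l$, we obtain compact sets $G_a$ with lengths $l_a$, indexed by finitely many \emph{labels} $a=(\text{box},\text{length},\text{number})$, such that:
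\begin{itemize}
\item $\nu(\bigcup G_a)>1-\kappa$ and $\sum_ae^{-(h+\beta/2)l_a}\leq\frac12$;
\item two points of $G_a$ in the same local leaf remain $\eps/2$-close under $\hat f^t$ for $0\leq t\leq l_a$.
\end{itemize}
Put $\hat g=g^{\pm1}$ according to the type. Call two $\eps$-close points \emph{related} if they are aligned (forward type), or if they are not aligned (backward type). By (A1), related points remain related under $\hat g$ as long as they remain $\eps$-close. By (A3) and compactness, there are $n_1$ and small neighborhoods $G'_a$ of the $G_a$ such that, for $g$ $C^0$-close to $f$:
\begin{itemize}
\item[($\dagger$)] If $x,y\in G'_a$ and $\hat g^{-t}x,\hat g^{-t}y$ are related for $0\leq t\leq n_1$, then $\hat g^tx,\hat g^ty$ are $\eps$-close for $0\leq t\leq l_a$.
\end{itemize}

\noindent\emph{Coding.} Let $\cW$ be the set of measures that give mass larger than $1-\kappa$ to $\bigcup G'_a$. Read the orbit segment in the direction of $\hat g$, as $x_0,\dots,x_n$. Thus $x_0=x$ in the forward type and $x_0=g^n(x)$ in the backward type. First record the $\cP$-itinerary up to time $n_1$. Then proceed step by step. If the current point lies in some $G'_a$, record $a$ and advance by $l_a$. Otherwise record its cell of $\cP$ and advance by $1$.

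Steps of the second kind occur at most $2\kappa n$ times. Give them the weight $1/(2\#\cP)$, and give the label $a$ the weight $e^{-(h+\beta/2)l_a}$. The weights add up to at most $1$, so the records with a given number of steps have total weight $O(1)$. Each record has weight at least $C^{-1}e^{-(h+\beta/2)n}(2\#\cP)^{-2\kappa n}$. Hence there are at most $e^{(h+\beta)n}$ records. We add to the record the cell of $x_n$, which does not affect this estimate.

Consider two segments with the same record. If $x_0,y_0$ are related, then by ($\dagger$) and induction $x_t,y_t$ are related for all $t\leq n$. In the forward type this is coherence. In the backward type, $g^n(x)$ and $g^n(y)$ are $\eps$-close, and we have shown that if they are not aligned then neither are $x$ and $y$. This is coherence again.
\end{proof}

\subsection{Proof of Theorem \ref{t.srb}}

Let $\cT$ be given by Proposition \ref{p.typical}, and let $\hat\mu$ be the ergodic decomposition of $\mu$. If (i) fails, the support of $\hat\mu$ contains an ergodic $\nu_0$ with
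\[
3c:=\textstyle\int\psi\,d\nu_0-h^*(\nu_0)>0 .
\]
Let $\cW_0$ be the neighborhood of $\nu_0$ given by Proposition \ref{p.coherent} with error $c$, reduced so that $\int\psi$ varies on it by less than $c$. Put $\beta=c\,\hat\mu(\cW_0)/8$. In the same way, with error $\beta$, attach a neighborhood to every ergodic measure. Let $\cP$ be a partition of diameter less than $\eps$, and fix $C_2>2\beta+\log\#\cP+\max|\psi|$. Select finitely many of these neighborhoods, $\cW_1,\dots,\cW_N$, whose union has $\hat\mu$-measure larger than $1-\beta/C_2$.

Define a function $\Phi$ on measures by $\Phi=-c$ on $\cW_0$, by $\Phi=2\beta$ on the rest of $\bigcup\cW_j$, and by $\Phi=C_2$ elsewhere. It is upper semi-continuous, and $\int\Phi\,d\hat\mu\leq-5\beta$. Fix a large $L$ such that $\int\Phi(\delta^f_L(x))\,d\mu<-4\beta$ and $\log(N+2)<\beta L$.

The \emph{class} of an orbit segment of length $L$ is the first $j$ such that its empirical measure lies in $\cW_j$, or $N+1$ if there is none. Let $g$ be $C^0$-close to $f$. The segments of class $j$ are covered by $n_j$ sets that are $L$-coherent, and they satisfy $S^g_L\psi\geq s_j$, where
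\begin{equation}\label{e.class}
n_je^{-s_j}\leq e^{L\Phi_j}
\end{equation}
and $\Phi_j$ is the value of $\Phi$ on the class. For $j\leq N$ this follows from Propositions \ref{p.typical} and \ref{p.coherent}. For $j=N+1$ we use the $\cP$-itineraries.

If $\eta$ and $\cW$ are small and $\delta^g_n(x)\in\cW$, then the average of $\Phi(\delta^g_L(g^tx))$ over $0\leq t<n$ is less than $-4\beta$. So for some offset in $[0,L)$, cutting the orbit into blocks of length $L$ gives classes $j_1,j_2,\dots$ with $L\sum\Phi_{j_i}\leq-3\beta n$. There are at most $Le^{\beta n}$ choices for the offset and the classes.

Fix such a choice, one coherent set for each block, and the $\cP$-itineraries of the two incomplete blocks. Let $Z\subset D$ be the corresponding set of points. They are pairwise aligned, and by coherence so are the points of $g^n(Z)$. By (A2), \eqref{e.jac} and the area formula,
\[
\vol_D(Z)\leq Ce^{\eta n-\sum s_{j_i}}.
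\]
Summing with the help of \eqref{e.class}, the total volume is at most $Ce^{(\eta-2\beta)n}$. This gives (ii) if $\eta<\beta$.\qed

\section{Perturbations along towers}\label{s.towers}

Here we prove Theorems \ref{t.conformal} and \ref{t.nonzero}. Both proofs place a finely oscillating perturbation in the middle of a high tower.

\subsection{Towers and laminates}\label{ss.towers}

\begin{lema}\label{l.tower}
There is $c_0>0$ with the following property. For any $f\in\cU$ and $T\geq1$ there are open sets $B\Subset B'$ such that:
\begin{itemize}
\item $\overline{B'}$ is disjoint from its first $3T$ iterates;
\item $B'$ is a finite union of arbitrarily small open sets with disjoint closures, called its \emph{pieces};
\item $\mu(B)\geq c_0/T$ for every visible measure $\mu$ of any $g\in\cU$ that is $C^0$-close enough to $f$.
\end{itemize}
\end{lema}

\begin{proof}
We use the topological towers of \cite[\S3]{BC}, see also \cite{C2}. There is $\kappa_d$, depending only on $d$, such that any compact set without periodic points of period at most $\kappa_dN$ is covered by $\kappa_dN$ consecutive iterates of an open set whose closure is disjoint from its first $N$ iterates. To get small pieces, take $N=10dT$, cover this closure by $d+1$ families of small open sets, with disjoint closures in each family, and push the $j$-th family by $f^{4jT}$.

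It remains to bound the mass near the compact set $P$ of points of period at most $\kappa_dN$. In a $\cC$-disc, the points with a given fine itinerary of length $n$ have volume $O(e^{-\psi_0n})$, by (A1) and (A2). So by (E2), any limit $\mu$ of visible measures of maps $g\to f$ (in the $C^0$ topology) has entropy at least $\psi_0$. Hence $\mu(P)\leq1-2c_1$, where $2c_1=\psi_0/(d\log H)$. These limits form a compact set. So $P$ has an open neighborhood whose complement has mass at least $c_1$ for the visible measures of all nearby $g$. We build the tower over this complement.
\end{proof}

Let $f\in\cT\cap\cU$, let $s>0$ be small, and put $\tau=\lfloor sT\rfloor$. Fix a smooth $1$-periodic function $\phi$ with $|\phi'|\leq1$ and $\phi'=1$ on $[0,\frac13]$. Fix also a bump function $\theta$ supported in $B'$ and equal to $1$ near $\overline B$. For each piece $b$ we choose a point $x_b\in b$ and a \emph{window} $[t_b,t_b+m]\subset[T,T+\tau)$. A \emph{tower perturbation} of $f$ is a map $g=f\circ h$, where $h$ is the identity except on floors $f^t(b)$ with $t$ in the window. There it is given, in an exponential chart, by a \emph{laminate}
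\[
h(y)=y+\delta\,\theta(f^{-t}y)\,\phi\big(\ell(y)/\delta\big)\,Y .
\]
Here $Y$ is a vector and $\ell$ is a smooth function, both depending on $b$ and $t$, with $\|Y\|,\|d\ell\|\leq C_*$. Thus
\[
Dh=\mathrm{Id}+\theta\,\phi'(\ell/\delta)\,Y\otimes d\ell+O(\delta).
\]

The parameters are always chosen in the following order. First come $m$, $C_*$ and a large number $R$. Then $T$ is taken large, then the pieces small, then $\delta$ small. Finally $g$ is replaced by a $C^\infty$-close element of $\cT$. We write $o(1)$ for errors that can be made arbitrarily small \emph{after} $T$ has been fixed. The $C^2$ norm $\|g\|_2$ is $O(1/\delta)$, with a constant independent of $T$.

We will use the following consequence of the disjointness of the floors. If $\mu$ is $g$-invariant, $X$ is a Borel set and $I\subset[0,3T]$ is an interval of integers, then
\begin{equation}\label{e.floors}
\mu\{x\in B':\ g^t(x)\notin X\text{ for all }t\in I\}\leq\mu(M\setminus X)/\#I .
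\end{equation}

\subsection{Flat plaques}

Let $\mu$ be an ergodic SRB measure of $g$, and let $u$ be such that $\lambda_u>\max(0,\lambda_{u+1})$. Let $E^+\oplus E^-$ be the corresponding Oseledets splitting, with $\dim E^+=u$, and let $W^+$ be the fast unstable manifolds. A point $x$ is \emph{$(K,c)$-regular} if:
\begin{itemize}
\item[(R1)] $W^+(x)$ contains a disc of radius $1/(K\|g\|_2)$ centered at $x$, on which the tangent plane and the logarithm of the conditional density are $K\|g\|_2$-Lipschitz;
\item[(R2)] the angle between $E^+(x)$ and $E^-(x)$ is at least $1/K$, and for all $n\geq0$,
\[
\conorm(Dg^n|_{E^+(x)})\geq K^{-1}e^{cn}\max\big(1,\|Dg^n|_{E^-(x)}\|\big).
\]
\end{itemize}

For a piece $b$, put $A_b=Df^T(x_b)$. Let $\Pi_b$ be the image under $Df^{t_b}(x_b)$ of the span of the $u$ singular directions most expanded by $A_b$. In the chart around $f^{t_b}(b)$, tile $\Pi_b$ by cubes of side $R\delta$. A \emph{flat plaque} is a part of a leaf of $W^+$ which is a graph of slope less than $1/R$ over one of these cubes, and on which the density varies by a factor less than $1+1/R$. The flat plaques form a measurable partition of their union, and the conditional measures of $\mu$ on them are the normalized densities.

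\begin{lema}\label{l.flat}
Given $c>0$, let $s$ be small enough. Then for any $K$, and for $T$ large in terms of $K$, $R$ and $C_*$, the following holds. If $x\in b$ and $g^t(x)$ is $(K,c)$-regular for some $0\leq t<\tau$, then $g^{t_b}(x)$ lies in a flat plaque.
\end{lema}

\begin{proof}
Put $y=g^t(x)$ and $n=t_b-t\geq T/2$. No laminate is met during these $n$ steps, so $Dg^n=Dg^n(y)+o(1)$ on the ball $B(y,\delta)$. By (R1), $W^+(y)$ contains a disc of radius $\delta e^{-cT/4}$ on which the tangent plane and the logarithm of the density vary by $O(e^{-cT/4})$. By (R2), $Dg^n$ expands these planes at least by a constant times $e^{cT/2}$. Its Jacobians on them agree up to a factor $1+O(e^{-cT/4})$, and it sends them within $O(e^{-cT/2})$ of $E^+(g^n(y))$. So the image contains a disc of radius much larger than $R\delta$, with almost constant direction and density.

It remains to compare this direction with $\Pi_b$. For $s$ small, (R2) gives $\conorm(A_b|_{E^+(x)})\geq e^{cT/2}\sigma_{u+1}(A_b)$. Hence $A_bE^+(x)$ is within $O(e^{-cT/2})$ of the image of the $u$ most expanded singular directions. The remaining steps, fewer than $\tau$, multiply the angle by $O(H^{2\tau})$.
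\end{proof}

\subsection{Exchanging two directions}

The next lemma is a variant, with laminates, of the perturbation lemma of \cite{BoV}.

\begin{lema}\label{l.exchange}
For every small $\alpha>0$ there are $m$, $C_*$ and $R$ with the following property. Let $A_0,\dots,A_{m-1}$ be linear maps of $\RR^d$ with $\|A_t^{\pm1}\|\leq H$, and let $A$ be their product. Let $U,S$ be subspaces of complementary dimensions such that
\begin{equation}\label{e.nondom}
\|A|_S\|>\tfrac12\conorm(A|_U),
\end{equation}
and let $e\in U$ be a unit vector. Then there are maps $h_t(y)=y+\phi(\xi_t(y))Y_t$, $0\leq t\leq m$, with $\xi_t$ linear, $\|Y_t\|\|\xi_t\|\leq4\alpha$ and $\|Y_t\|,\|\xi_t\|\leq C_*$, such that $\Psi=h_mA_{m-1}h_{m-1}\cdots A_0h_0$ satisfies
\[
D\Psi(y)\,U\cap AS\neq\{0\}
\]
on at least one tenth of any curve of length at least $R$ whose tangent is $1/R$-close to $e$.
\end{lema}

\begin{proof}
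We denote by $U_t,S_t,w_t,\xi_t$ the images of subspaces, vectors and covectors under $A_{t-1}\cdots A_0$.

We first make the angle between the two subspaces smaller than $2\alpha$ at some time $t_1\leq m$. If $\angle(U_t,S_t)<\alpha$ for some $t$, no perturbation is needed. Otherwise, let $w\in S$ be a most expanded unit vector. Take a most expanded unit covector on $U$, add to it $\pm\frac12\langle e,\cdot\rangle$, and extend it by zero on $S$. With the right sign we obtain $\xi$ such that $|\xi(e)|\geq\frac12$ and such that $b_t:=\|w_t\|\,\|\xi_t|_{U_t}\|$ satisfies $b_m\geq b_0/6$. Put $a_t=\alpha^2/b_t$ and $\Sigma_t=a_0+\dots+a_{t-1}$. If $b_t\Sigma_t\leq1/\alpha$ for all $t\leq m$, then $a_t\geq\alpha^3\Sigma_t$, and so
\[
b_m\Sigma_m\geq\tfrac16\alpha^2(1+\alpha^3)^{m-1}.
\]
This is a contradiction for $m$ large. Let $t_1$ be a time with $b_{t_1}\Sigma_{t_1}>1/\alpha$, and put $Y_t=a_tw_t$ for $t<t_1$. The bound on the angles gives $\|Y_t\|\|\xi_t\|\leq2\alpha$. Since $\xi_t(Y_t)=0$, the phase $\xi_t(y)$ is constant along orbits up to time $t_1$. When it lies in $[0,\frac13]$ modulo $1$, the composition is affine and sends $U$ to
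\[
U'=(\mathrm{Id}+\Sigma_{t_1}w_{t_1}\otimes\xi_{t_1})\,U_{t_1},
\]
which makes an angle less than $2\alpha$ with $S_{t_1}$. If no perturbation was needed, we put $U'=U_{t_1}$.

Next choose a unit vector $v\in U'$ and a vector $Y$ with $\|Y\|\leq2\alpha$ and $v+Y\in S_{t_1}$. Let $e'$ be a unit vector along the image of $e$, with $\langle v,e'\rangle\geq0$. The covector $\zeta=\langle v+e',\cdot\rangle/(1+\langle v,e'\rangle)$ has norm less than $2$, and $\zeta(v)=\zeta(e')=1$. At time $t_1$ we use the covector $N\zeta$ and the vector $Y/N$, with $N$ large. We do not perturb afterwards.

The conclusion holds whenever both phases lie in $[0,\frac13]$ modulo $1$. Along a curve as in the statement, the first phase moves at an almost constant speed. In each of its good intervals, the second phase moves at an almost constant and much larger speed. So the proportion tends to at least $1/9$ as $N$ and then $R$ tend to infinity. This does not depend on the initial values of the two phases.
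\end{proof}

\subsection{Equal exponents, proof of Theorem \ref{t.conformal}}

For $a\in\RR^d$, strictly decreasing along the indices of each bundle $F_j$, put $L_a(g,\mu)=\sum a_i\lambda_i(g,\mu)$. The partial sums $\lambda_1+\dots+\lambda_i$ are upper semi-continuous in $(g,\mu)$, and they are continuous when $i$ separates two bundles. The other partial sums enter $L_a$ with positive coefficients. So
\[
\bar L_a(g)=\max_{\mu\in\cN_V(g)}L_a(g,\mu)\qquad(\max\emptyset=-\infty)
\]
is upper semi-continuous in $g$. It is convex and uniformly Lipschitz in $a$. Hence a generic $f\in\cR$ is a continuity point of all the functions $\bar L_a$.

Suppose that the theorem fails at such an $f$. If $a$ has zero sum in each bundle, then $\bar L_a(f)>0$. Move $a$ slightly, to a point where $a\mapsto\bar L_a(f)$ is differentiable. Then all the maximizers, and almost all their ergodic components, have the same vector of exponents $\lambda^*$, namely the gradient. Moreover $\lambda^*_i>\lambda^*_{i+1}$ for some $i$ such that $i$ and $i+1$ are indices of the same bundle. Let $u\leq i$ be the multiplicity of $\lambda^*_1>0$, and put $c=\frac12\big(\lambda^*_u-\max(0,\lambda^*_{u+1})\big)$.

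\begin{lema}\label{l.regular}
Let $g_k\to f$ with $g_k\in\cT$, and let $\mu_k\in\cN_V(g_k)$ be ergodic maximizers of $L_a$. If $n_k\to\infty$, then $\frac1{n_k}\log\sigma_j(Dg_k^{n_k})\to\lambda^*_j$ in $\mu_k$-probability. For every $\kappa>0$ there is $K$ such that, for large $k$, the $(K,c)$-regular points have $\mu_k$-measure larger than $1-\kappa$.
\end{lema}

\begin{proof}
We may assume that $\mu_k\to\mu$. By the continuity of $\bar L_a$, the measure $\mu$ is a maximizer and each partial sum of exponents converges. So $\lambda_j(g_k,\mu_k)\to\lambda^*_j$. For a fixed large $N$, the functions $\frac1N\log\sigma_j(Dg_k^N)$ are close to $\lambda^*_j$ in $L^1(\mu_k)$ when $k$ is large. By submultiplicativity, $\frac1{n_k}\log\|\wedge^jDg_k^{n_k}\|$ is bounded above by a function that is $L^1$-close to $\lambda^*_1+\dots+\lambda^*_j$. Its integral is at least $(\lambda_1+\dots+\lambda_j)(g_k,\mu_k)$. This gives the first assertion.

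Similarly, $\frac1N\log|\det Dg_k^N|_{E^+}|$ is at most $\frac1N\log\|\wedge^uDg_k^N\|$ and has almost the same integral, so the two are $L^1$-close. Dividing by the first $u-1$ singular values, we see that $\frac1N\log\conorm(Dg_k^N|_{E^+})$ is $L^1$-close to $\lambda^*_u$. The same argument for the inverse shows that $\frac1N\log\|Dg_k^N|_{E^-}\|$ is $L^1$-close to $\lambda^*_{u+1}$. By the maximal inequality, on a set of measure $1-\kappa$ these errors have small averages over all the time intervals containing $0$. This set lies in a Pesin block for $E^+\oplus E^-$ whose constants do not depend on $k$, which gives (R2). After multiplying the distances by $\|g_k\|_2$, the maps $g_k$ have bounded $C^2$ norms. The unstable manifold theorem on this block and the formula for the densities then give (R1).
\end{proof}

We now build a sequence $g_k\to f$ that contradicts this lemma. Fix $s$ as in Lemma \ref{l.flat}, and small compared with $(\lambda^*_i-\lambda^*_{i+1})/\log H$. For each $k$, let $m,C_*,R$ be given by Lemma \ref{l.exchange} with $\alpha=1/k$.
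\smallskip

\noindent\emph{Windows.} Let $X_n$ be the set of points $y$ such that, for \emph{any} subspaces $U,S\subset T_yM$ of dimensions $i$ and $d-i$, there is $t\leq n$ for which their images under $Df^t$ satisfy \eqref{e.nondom} with $A=Df^m$. These sets are open and increase with $n$. If $y$ belongs to none of them, then $\omega(y)$ has a dominated splitting with a first bundle of dimension $i$. Since $V$ is homogeneous, $\bigcup X_n$ has full measure for all the measures of $\cN_V(f)$. By compactness, there are $n$ and an open set $X\Subset X_n$ to which they all give mass larger than $1-1/k$.

Choose $f_k\in\cT$ so close to $f$ that the same two properties of $X$ hold for $f_k$. Take $T$ large, in particular as in Lemma \ref{l.flat} with $K=k$, and consider tower perturbations $g$ of $f_k$ of $C^1$ size $O(1/k)$. An orbit meets the laminates at most $2m+2$ times in $T$ steps. So $g$ is $\eta$-close to $f_k$ for the pair $(M,\cC)$, where $\eta\to0$ as $T\to\infty$. By Corollary \ref{c.srb}, for $T$ large every ergodic measure of $\cN_V(g)$ gives mass larger than $1-1/k$ to $X$.
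\smallskip

\noindent\emph{The perturbation.} Call a piece $b$ \emph{active} if one of its floors between $T$ and $T+\tau/2$ has a closure that meets $\overline X$. For such a piece put
\[
A_b=Df_k^T(x_b),\qquad A'_b=Df_k^T(f_k^{T+\tau}(x_b)).
\]
Let $U$ be the span of the $i$ singular directions most expanded by $A_b$, and let $e\in U$ be the first of them. Let $S$ be the span of the $d-i$ singular directions least expanded by $A'_b$. We transport these objects along the orbit of $x_b$. By the definition of $X$, there is a window in $[T,T+\tau)$ on which \eqref{e.nondom} holds. On its floors we place the laminates of Lemma \ref{l.exchange}. Before the time $t_1$ of that lemma, the functions $\ell$ on successive floors are the images under $f_k$ of a single function. At the scale $R\delta$, and where $\theta=1$, the dynamics in the window is then the linear model up to $o(1)$. The other pieces are not perturbed. This defines $g_k\in\cT$, and $g_k\to f$.

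Call $x\in b$ \emph{successful} if $b$ is active, $\theta=1$ near $x$, and both phases of its orbit lie in $[0,\frac13]$ modulo $1$. Then $Dg_k^{2T+\tau}(x)=A'_bPA_b+o(1)$, where $\|P\|\leq H^\tau$ and $PA_bU\cap S\neq\{0\}$. Write each of $\wedge^iA_b$ and $\wedge^iA'_b$ as its leading rank-one part plus a remainder. The term with the two leading parts vanishes, so
\begin{equation}\label{e.drop}
\frac{\|\wedge^iDg_k^{2T+\tau}(x)\|}{\|\wedge^iA'_b\|\,\|\wedge^iA_b\|}\leq H^{d\tau}\Big(\frac{\sigma_{i+1}}{\sigma_i}(A_b)+\frac{\sigma_{i+1}}{\sigma_i}(A'_b)\Big)+o(1).
\end{equation}

\noindent\emph{The contradiction.} Let $\mu_k$ be as in Lemma \ref{l.regular}, and fix $\kappa<sc_0/100$. Let $X'$ be the set of $(K,c)$-regular points $y$ such that the exponential rates of all the singular values of $Dg_k^T(y)$, $Dg_k^T(g_k^Ty)$ and $Dg_k^{2T}(y)$ are $s$-close to $\lambda^*$. For a suitable $K$ and all large $k$, we have $\mu_k(X')>1-\kappa$. Call $x\in B'$ \emph{good} if one of its first $\tau$ iterates lies in $X'$.

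At a good point, the left side of \eqref{e.drop} is at least $e^{-O(s)T}$, while the right side is at most $e^{-(\lambda^*_i-\lambda^*_{i+1}-O(s))T}$. So good points are not successful. By \eqref{e.floors}, the successful points have measure at most $\kappa/\tau$.

On the other hand, by Lemma \ref{l.tower} and \eqref{e.floors}, the good points of $B$ in active pieces have measure at least $c_0/(2T)$ for large $k$. By Lemma \ref{l.flat} they enter their window on flat plaques. Each of these plaques is foliated by curves as in Lemma \ref{l.exchange}, so at least $1/20$ of its conditional measure comes from successful points. Hence $c_0/(40T)\leq\kappa/\tau$, contrary to the choice of $\kappa$.\qed

\subsection{Non-zero exponents, proof of Theorem \ref{t.nonzero}}

The function $\bar\psi_j(g)=\max_{\cM(g)}\int\psi^g_j$ is upper semi-continuous on $\cR\cap\cU'$. So $\{\bar\psi_j<0\}$ is relatively open, and a generic $f$ does not lie on its boundary. Suppose that $\bar\psi_j(f)=0$ for such an $f$, satisfying Theorem \ref{t.conformal}. Then $j\geq2$. To get a contradiction, we fix a small $\alpha>0$ and find $g\in\cT$ within $O(\alpha)$ of $f$ such that $\bar\psi_j(g)<0$.

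The ergodic measures of $\cN_V(f)$ have positive exponents on $F_1$. By compactness, $\int\log\conorm(Df^N|_{F_1})\,d\mu>0$ on $\cN_V(f)$ for some $N$. We take $E^+=F_1$. Lemma \ref{l.pliss}, the domination and the usual estimates at hyperbolic times \cite[\S2]{ABV} give $c>0$ and a $C^1$-neighborhood of $f$ with the following property. For each $\kappa>0$ there is $K$ such that, if $g$ is a smooth map in this neighborhood that is $C^0$-close to $f$, the $(K,c)$-regular points have mass larger than $1-\kappa$ for any ergodic SRB measure of $g$ on $V$ that is close to $\cN_V(f)$.

Fix $s$ as in Lemma \ref{l.flat}, then $\kappa$ small and $R$ large compared with $\alpha$, then $K$ and $T$. Put
\[
\gamma=c_0\alpha^2/(20T).
\]
Only now choose $f'\in\cT$, very close to $f$. By semi-continuity, $\cN_V(f')$ lies in a small neighborhood of $\cN_V(f)$, and $\bar\psi_j(f')<\gamma/2$. Let $(\Omega,\cC)$ be a volume expanding pair for $F_1$, where $\Omega$ is a small neighborhood of the maximal invariant set of $f$ in $V$. Let $\Lambda$ be the maximal invariant set of $f'$ in $\Omega$.

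We perturb $f'$ on the floor $T$ only, over the pieces for which the closure of this floor meets $\Lambda$. At a point of the intersection, choose a unit vector $v\in F_j$. Choose a linear function $\ell$ of bounded norm such that $\ell(v)=1$, $\ell$ vanishes on $F_{j+1}\oplus\dots\oplus F_l$, and $\ell$ equals $1$ on some unit vector of $F_1$. We use the laminate with $Y=\alpha v$. Keeping $T$ fixed and letting the pieces and $\delta$ shrink, we obtain maps $g_k\in\cT$ within $O(\alpha)$ of $f$, which converge to $f'$ in the $C^0$ topology.

Up to $o(1)$, the derivative $Dh$ preserves all the bundles $F_i\oplus\dots\oplus F_l$. It acts trivially on their successive quotients, except on the $j$-th one, where its determinant is $1+\alpha\theta\phi'(\ell/\delta)$. Since dominated splittings depend continuously on the cocycle, this has two consequences. First, $g_k$ is $\eta_k$-close to $f'$ for $(\Omega,\cC)$, with $\eta_k\to0$. Second, for any $g_k$-invariant measure $\mu_k$ on $V$,
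\begin{equation}\label{e.jensen}
\int\psi^{g_k}_j\,d\mu_k=\int\psi^{f'}_j\,d\mu_k+\int_{\text{floor }T}\log\big(1+\alpha\theta\phi'(\ell/\delta)\big)\,d\mu_k+o(1),
\end{equation}
where $\psi^{f'}_j$ is extended continuously.

If some $\cM(g_k)$ is empty, we are done. Otherwise let $\mu_k\in\cM(g_k)$ be ergodic and realize $\bar\psi_j(g_k)$, and assume that $\mu_k\to\mu$. These are visible SRB measures. They have positive exponents on $F_1$, because $\cN_V(g_k)$ is close to $\cN_V(f)$ when $\alpha$ is small. By Corollary \ref{c.srb}(b) we have $\mu\in\cN_V(f')$, and then $\mu\in\cM(f')$ by ($*$). So for large $k$, the first term on the right of \eqref{e.jensen} is less than $\gamma/2$, and the regular points have $\mu_k$-measure larger than $1-\kappa$.

By Lemma \ref{l.flat} and \eqref{e.floors}, the flat plaques cover the floor $T$ up to measure $\kappa/\tau$. They are almost tangent to $F_1$, so on each of them the phase $\ell/\delta$ runs at an almost constant speed through at least a constant times $R$ periods. Moreover $\theta$ is constant on each plaque up to $o(1)$. We have $\log(1+x)\leq x-x^2/4$ for $|x|\leq\frac12$, as well as $\int_0^1\phi'=0$ and $\int_0^1(\phi')^2\geq\frac13$. So the conditional mean of the logarithm on a flat plaque is at most $-\alpha^2\theta^2/12+O(1/R)$. The floor has measure at most $1/T$, and the part where $\theta=1$ has measure at least $c_0/T$. Hence the second term in \eqref{e.jensen} is at most
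\[
-\frac{c_0\alpha^2}{12T}+O\Big(\frac1{RT}\Big)+O\Big(\frac\kappa\tau\Big)\leq-\gamma .
\]
Therefore $\bar\psi_j(g_k)<0$ for large $k$, as required.\qed

\end{document}
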